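\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Fattening of cones and self-expanders for fractional mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the evolution of mean convex cones by fractional mean curvature, in every dimension and for every order $s\in(0,1)$. No regularity of the cone is assumed. If the cone minimizes the fractional perimeter from the inside, then it does not move. Otherwise it is foliated by the dilations of a smooth self-expander with positive fractional mean curvature (see Theorem \ref{main}). Consequently, a stationary cone fattens under the level set flow if and only if it is not minimizing. We also solve the nonlocal version of a smoothing problem of Lawson.
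\end{abstract}

\maketitle

\section{Introduction}

Caffarelli--Roquejoffre--Savin \cite{CRS} introduced the minimizers of the fractional perimeter of order $s\in(0,1)$, and showed that their singularities are modelled on minimizing cones. Such cones are half-spaces in $\R^2$ by Savin--Valdinoci \cite{SV}, and in $\R^n$ for $n\le7$ and $s$ close to $1$ by Caffarelli--Valdinoci \cite{CV}. Cones which are only stationary are far more numerous. They include the cross $\{|x_1|>|x_2|\}$ in the plane and the nonlocal Lawson cones of D\'avila--del Pino--Wei \cite{DDW}. Here stationary means that the \emph{fractional mean curvature}
\begin{equation}\label{H}
H(E,x)=\lim_{\ep\to0}\int_{|z-x|>\ep}\frac{\chi_{E^c}(z)-\chi_E(z)}{|z-x|^{n+s}}\,dz
\end{equation}
vanishes on the boundary.

The \emph{fractional mean curvature flow} moves $\partial E$ with inner normal velocity $H$. Its level set formulation is due to Imbert \cite{Im} (see also \cite{CS,CMP}). The zero level set may acquire interior points. This is called \emph{fattening}, and it expresses the non-uniqueness of the evolution. The basic test case leads to the following problem.

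\smallskip
\emph{Which stationary cones fatten under the fractional mean curvature flow, and how regular are the flows which come out of them?}
\smallskip

For the classical mean curvature flow, the connection between this problem and minimality goes back to Ilmanen \cite{Il}. Ding \cite{D} proved that a $C^{3,\al}$-regular mean convex cone which is not minimizing contains a smooth self-expander with positive mean curvature. He also showed that no nontrivial self-expander comes out of a minimizing cone with an isolated singularity. Z. Wang \cite{W} extended the existence theorem to cones with arbitrary singular sets. Chodosh--Daniels-Holgate--Schulze \cite{CDS} showed that in low dimensions the flow of the cone decides fattening at an isolated conical singularity. These works use that classical self-expanders are minimal hypersurfaces for the weight $e^{|x|^2/4}$. We know of no such variational principle in the fractional case.

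For the fractional flow, Cesaroni--Dipierro--Novaga--Valdinoci \cite{CDNV} proved by explicit barriers that the planar cross fattens. Cesaroni--Novaga \cite{CN} constructed the self-expanders which come out of cones that are entire Lipschitz graphs. To our knowledge, neither a criterion for fattening nor the regularity of the flow was known for general cones.

In this paper we solve the problem for all $n\ge2$ and $s\in(0,1)$. Put
$$\al=\frac1{1+s},\qquad k(z)=|z|^{-n-s},\qquad L(A,B)=\int_A\int_Bk(x-z)\,dz\,dx.$$
An open set $\Om$ is \emph{mean convex} if $H(\Om,x)\ge0$ at every $x\in\partial\Om$ which lies on the boundary of a ball contained in $\Om$. It is \emph{inward minimizing} if
\begin{equation}\label{inmin}
L(F,\Om^c)\le L(F,\Om\setminus F)\qquad\text{for every bounded measurable }F\subset\Om,
\end{equation}
that is, if removing a bounded set never lowers the fractional perimeter. The smooth boundary $M$ of an open set $K$, with inner unit normal $\nu$, is a \emph{self-expander} if
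\begin{equation}\label{SE}
H(K,x)=\al\, x\cdot\nu\qquad\text{on }M.
\end{equation}
This says that $t^\al K$ is a fractional mean curvature flow for $t>0$. We write $\Om_t$ for the level set flow of the open set $\Om$ (see section 2).

\begin{theorem}\label{main}
Let $\Om\subset\R^n$ be a mean convex cone.
\begin{enumerate}
\item If $\Om$ is inward minimizing, then $\Om_t=\Om$ for all $t>0$.
\item If $\Om$ is not inward minimizing, then $\Om_t=t^\al K$, where $\overline K\subset\Om$ and $M=\partial K$ is a smooth properly embedded self-expander. Moreover, $M$ is a radial graph over $\Om\cap\Sp$, its fractional mean curvature is positive, and $\{t^\al M\}_{t>0}$ foliates $\Om$.
\end{enumerate}
\end{theorem}

We call a cone $\Om$ \emph{stationary} if $|\partial\Om|=0$ and both $\Om$ and $\R^n\setminus\overline\Om$ are mean convex. By \cite{CRS}, every nontrivial minimizing cone agrees almost everywhere with a stationary one.

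\begin{theorem}\label{fat}
Let $\Om$ be a stationary cone. If $\Om$ minimizes the fractional perimeter, then the level set flow of $\partial\Om$ equals $\partial\Om$ for all time. If it does not, then this flow has nonempty interior for every $t>0$.
\end{theorem}

By \cite{SV,CV}, every stationary cone other than a half-space therefore fattens when $n=2$, and when $n\le7$ and $s$ is close to $1$. Note that Theorem \ref{main} concerns the innermost flow. We do not claim that $M$ is the only self-expander in $\Om$.

Lawson asked in \cite[Problem 5.7]{Br} whether stable hypercones can be approximated by smooth hypersurfaces of positive mean curvature. This was settled in \cite{W}. We obtain the nonlocal statement, without any stability assumption.

\begin{corollary}\label{Lawson}
Let $\Om$ be a mean convex cone and let $Z\subset\Om$ be compact. Then there is an open set $U$ with $Z\subset U\subset\overline U\subset\Om$, whose boundary is smooth and has positive fractional mean curvature.
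\end{corollary}

As in Hardt--Simon \cite{HS} and in \cite{D}, regularity comes from comparing a hypersurface with its own dilations, and as in \cite{W} we use the level set flow to order them. The main estimate is a Harnack inequality for the weak flow (Theorem \ref{Harnack}), which bounds the speed from below by the volume recently swept out nearby. It is a parabolic relative of the inequality of Cabr\'e--Cozzi \cite{CC} on nonlocal minimal surfaces. A nonlocal gain in the comparison principle was also exploited by Cameron \cite{Cam}. We use the estimate twice. In section 4 it shows that $M$ is locally a Lipschitz graph. In section 5 it controls the error at infinity in a calibration argument, so that no analysis of the singular set of $\Om$ is needed.

\smallskip
\textbf{Conventions and notation.} A \emph{cone} is an open set $\Om\neq\emptyset,\R^n$ with $\la\Om=\Om$ for all $\la>0$. In particular $0\notin\Om$. Balls are open, and $B_r=B_r(0)$. The positive constants $c,C$ may vary between formulas. They depend only on $n$ and $s$ unless we say otherwise.

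\section{Preliminaries and notation}

We denote the truncated integral in \eqref{H} by $H_\ep(E,x)$. A set $E$ has an \emph{interior ball} at $x$ if $x\in\partial B$ for some ball $B\subset E$. The inner normal $\nu$ then points to the center of $B$, and
\begin{equation}\label{ball}
H(E,x)=H(B,x)-2\int_{E\setminus B}k(z-x)\,dz\in[-\infty,\infty).
\end{equation}
Here $H(B,x)=Cr^{-s}$ if $B$ has radius $r$. An \emph{exterior ball} is an interior ball of $E^c$. In that case $\nu$ points away from the center, and $H(E,x)=-H(E^c,x)\in(-\infty,\infty]$.

The fractional perimeter of $E$ in a ball $B$ is $P(E;B)=L(E\cap B,E^c)+L(E\setminus B,B\setminus E)$. The set $E$ is \emph{minimizing} if $P(E;B)\le P(E';B)$ for every ball $B$ and every $E'$ which agrees with $E$ outside $B$. If $\Om$ is inward minimizing, then the choice $F=\Om\cap B_R$ gives
\begin{equation}\label{finite}
L(\Om\cap B_R,\Om^c)\le L(B_R,B_R^c)<\infty.
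\end{equation}
Since $P(E\cap E';B)+P(E\cup E';B)\le P(E;B)+P(E';B)$, a set is minimizing if and only if both the set and its complement satisfy \eqref{inmin} (see \cite{CRS}).

The level set equation is
\begin{equation}\label{LS}
u_t+|Du|\,H\big(\{u(\cdot,t)\ge u(x,t)\},x\big)=0\qquad\text{in }\R^n\times(0,\infty).
\end{equation}
A bounded upper semicontinuous function $u$ is a \emph{subsolution} if
$$\psi_t+|D\psi|\,H\big(\{u(\cdot,t)\ge u(x,t)\},x\big)\le0$$
whenever a smooth $\psi$ touches $u$ locally from above at $(x,t)$, $t>0$. The second term is omitted if $D\psi=0$. \emph{Supersolutions} are lower semicontinuous, and are defined with touching from below, the set $\{u(\cdot,t)>u(x,t)\}$ and the opposite inequality. In \cite{Im} the test function replaces $u$ in a small ball around $x$. The form above follows by shrinking that ball, and is equivalent. We use the following results.

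\begin{lemma}[Imbert \cite{Im}]\label{Imbert}
Let $u_0$ be bounded and Lipschitz. Then \eqref{LS} has a unique bounded continuous solution with initial value $u_0$. If $v$ is a subsolution, $w$ is a supersolution and $v(\cdot,0)\le u_0\le w(\cdot,0)$, then $v\le w$. Subsolutions (supersolutions) are preserved by composition with continuous nondecreasing functions, and by upper (lower) relaxed limits of uniformly bounded sequences.
\end{lemma}

In particular, if $u$ is a solution, then $\chi_{\{u>0\}}$ is a supersolution, while $\chi_{\overline{\{u>0\}}}$ and $\chi_{\{u\ge\delta\}}$ are subsolutions. Comparison with $\chi_{\{u>0\}}$ shows that $\Om_t=\{u(\cdot,t)>0\}$ depends only on $\Om=\{u_0>0\}$. If also $\{u_0<0\}=\Om^-:=\R^n\setminus\overline\Om$, then the \emph{level set flow of $\partial\Om$} is
\begin{equation}\label{front}
\{u(\cdot,t)=0\}=\R^n\setminus(\Om_t\cup\Om^-_t).
\end{equation}

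From now on $\Om$ is a mean convex cone, $u$ is the solution with $u_0=\min\{1,\dist(\cdot,\Om^c)\}$, and $K=\Om_1$. By comparison, $0\le u\le1$ and $u$ is $1$-Lipschitz in $x$. We set $\Om_t=\Om$ for $t\le0$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item $\Om_t=t^\al K$ for $t>0$.
\item $H(K,x)\ge\al x\cdot\nu$ at each $x\in\partial K$ where $K$ has an interior ball, and $H(\overline K,x)\le\al x\cdot\nu$ at each $x\in\partial K$ where $K$ has an exterior ball.
\item Let $W\subset\Om$ be open with $\Om\setminus W$ bounded. If $H(W,x)\ge\al x\cdot\nu$ at each $x\in\partial W$ where $W$ has an interior ball, then $K\subset W$.
\item $u$ is nonincreasing in $t$, and $\bigcup_{t>0}\Om_t=\Om$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $u(\la x,\la^{1+s}t)$ is a solution whose initial positivity set is $\Om$. This gives (1).

Let $B_r(q)$ be the ball in (2), and put $\psi(z,t)=r^2-|t^{-\al}z-q|^2$. For an interior ball, $\psi$ touches $\chi_{\{u>0\}}$ from below at $(x,1)$. For an exterior ball, $1-\psi$ touches $\chi_{\overline{\{u>0\}}}$ from above. Since $\psi_t=-\al x\cdot D\psi$ at $(x,1)$, we get (2).

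For (3), let $w(\cdot,t)=\chi_{t^\al W}$ for $t>0$ and $w(\cdot,0)=\chi_\Om$. Then $w$ is lower semicontinuous. Suppose that $\psi$ touches $w$ from below at $(x,t)$. If $x\in t^\al W$, the first derivatives of $\psi$ vanish there. Otherwise $w=0$ along the curve $\tau\mapsto((\tau/t)^\al x,\tau)$, so $\psi_t=-\al x\cdot D\psi/t$. If moreover $D\psi\ne0$, then $t^\al W$ has an interior ball at $x$ with $\nu=D\psi/|D\psi|$, and $H(t^\al W,x)\ge\al x\cdot\nu/t$ by scaling. Hence $w$ is a supersolution and $u\le w$.

If $\Om$ has an interior ball at $x\in\partial\Om$, then $x\cdot\nu=0$, because the ray through $x$ avoids $\Om$. So (3) applies to $W=\Om$, and $\Om_t\subset\Om$. The Lipschitz bound now gives $u(\cdot,t)\le u_0$, and monotonicity follows by comparison. The last assertion follows from the continuity of $u$.
\end{proof}

\section{Harnack inequality for flows out of cones}

\subsection{Comparison of curvatures at a variable distance}
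At points which realize the distance between two sets, one compares curvatures by a translation. We need a distance which varies from point to point. The translation is then replaced by a map whose differential at the contact point is a similarity. This device is modelled on Caffarelli's sup-convolutions with variable radius \cite{Caf}.

\begin{lemma}\label{two}
There is $c_0=c_0(n,s)>0$ with the following property. Let $A$ be closed, $U$ be open, $x\in A$, $y\notin U$, and $d\in C^2(B_r(x))$. Suppose that $\dist(z,U^c)\ge d(z)$ for all $z\in A\cap B_r(x)$, and
$$\ell:=d(x)=|x-y|\in(0,c_0r],\qquad r|Dd(x)|+r^2\sup_{B_r(x)}|D^2d|\le c_0\ell.$$
Put $e=(y-x)/\ell$ and $\la=|e+Dd(x)|$. Then $U$ has an interior ball at $y$ with inner normal $-e$, and $A$ has an exterior ball at $x$ with inner normal $-(e+Dd(x))/\la$. Moreover, for every $R\ge r$,
\begin{equation}\label{twoineq}
H(U,y)+\frac{2\,|(U\setminus A)\cap B_R(x)|}{(2R)^{n+s}}\le\la^{-s}H(A,x)+\frac{C\ell}{r^{1+s}}+2\int_{A\setminus U}k(z-y)\,dz.
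\end{equation}
\end{lemma}

\begin{proof}
We have $B_\ell(x)\subset U$, and $A$ does not meet $\{z\in B_r(x):|z-y|<d(z)\}$. This gives the two balls.

Choose a rotation $O$ with $O(e+Dd(x))=\la e$ and $|O-I|\le C|Dd(x)|$. The matrix $N=\la O-I$ satisfies $N^Te=Dd(x)$ and $|N|\le Cc_0\ell/r$. Write $w=z-x$ and $q=|w|^2/r^2$, and define
$$\Phi(z)=z+(1-q)_+^3(\ell e+Nw).$$
Then $|D\Phi-I|\le C\ell/r$ and $|D^2\Phi|\le C\ell/r^2$. For small $c_0$, $\Phi$ is thus a $C^2$ diffeomorphism which is the identity outside $B_r(x)$. Also $\Phi(x)=y$ and $D\Phi(x)=\la O$. For $0<q<1$ we have $d(z)\ge\ell/2$ and
$$|\ell e+Nw|\le\ell+Dd(x)\cdot w+\frac{|Nw|^2}{2\ell}\le d(z)+Cc_0\ell q.$$
Hence $|\Phi(z)-z|\le(1-q)(d(z)+Cc_0\ell q)<d(z)$. It follows that $\Phi(A\cap B_r(x))\subset U\cup\{y\}$. Also $A\cap B_r(x)\subset U$.

Taylor's formula for $|w|\le r$, and $\Phi(z)=z$ for $|w|\ge r$, give
$$\big|k(\Phi(z)-y)\det D\Phi(z)-\la^{-s}k(w)\big|\le C\ell r^{-2}\min\{|w|,r\}\,k(w).$$
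The right side has integral $C\ell r^{-1-s}$, because $s<1$. The sets $\Phi^{-1}(B_{\la\ep}(y))$ and $B_\ep(x)$ differ within a shell of width $O(\ep^2)$, which contributes $O(\ep^{1-s})$. Changing variables, we obtain
$$H(\Phi(A),y)\le\la^{-s}H(A,x)+C\ell r^{-1-s}.$$
On the other hand, $k(z-y)\ge(2R)^{-n-s}$ on $B_R(x)$, so
$$H(\Phi(A),y)\ge H(U,y)+\frac{2\,|(U\setminus\Phi(A))\cap B_R(x)|}{(2R)^{n+s}}-2\int_{A\setminus U}k(z-y)\,dz.$$
Finally $|\Phi(A\cap B_r(x))|\le|A\cap B_r(x)|+C\ell r^{n-1}$. Therefore replacing $\Phi(A)$ by $A$ in the volume term costs at most $C\ell r^{-1-s}$, and \eqref{twoineq} follows.
\end{proof}

\subsection{A lower bound for the speed}
We now double the variables, in the manner of Ishii--Lions \cite{IL}.

\begin{theorem}\label{Harnack}
Let $\rho>0$, $0<t<t'$, $x\in\Om_{t'}$ and $y\notin\Om_t$. Then
\begin{equation}\label{Har}
|x-y|\ge\frac c{\rho^{n+s}}\int_t^{t'}\big|B_\rho(x)\cap(\Om_{\tau-\rho^{1+s}}\setminus\Om_\tau)\big|\,d\tau.
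\end{equation}
\end{theorem}

\begin{proof}
By scaling we assume $\rho=1$. Fix $x_0\in\R^n$ and set
$$\varphi(z)=(1+|z-x_0|^2)^{-\frac{n+s}2},\qquad \mu(\tau)=|B_1(x_0)\cap(\Om\setminus\Om_\tau)|.$$
By Lemma \ref{basic}, $\Om_t\setminus\Om_{t'}$ meets each ray in an interval of the form $(t^\al b,t'^\al b]$. So $\mu$ is nondecreasing and locally Lipschitz on $(0,\infty)$, and $\mu(0+)=0$. Fix $r=r(n,s)\le1$ such that $r|D\varphi(x)|+r^2\sup_{B_r(x)}|D^2\varphi|\le c_0\varphi(x)$ for all $x$.

Let $0<t_0<t_1$. With constants $C_1\ge1$ and $c_1>0$ to be chosen, put $a(\tau)=0$ for $\tau\le t_0$, and
$$a(\tau)=c_1\min\{1,(t_1-\tau)_+\}\int_{t_0}^\tau e^{-C_1(\tau-\sigma)}d\mu(\sigma)\quad(\tau\ge t_0),\qquad\Theta(\tau)=\int_0^\tau a.$$
Then $a$ is Lipschitz and supported in $[t_0,t_1]$, and
\begin{equation}\label{ode}
a'+C_1a\le c_1\mu',\qquad 0\le a\le c_1|B_1|,\qquad0\le\Theta\le c_1|B_1|.
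\end{equation}
We require $c_1|B_1|\le c_0r$. For $\delta>0$ let $A_\tau=\{u(\cdot,\tau)\ge\delta\}$. We claim that
\begin{equation}\label{claim}
|x-y|\ge\varphi(x)\big(\Theta(t')-\Theta(t)\big)\qquad\text{for all }t,t'>0,\ x\in A_{t'},\ y\notin\Om_t.
\end{equation}

Suppose not. Then the quotient of the two sides, over the configurations with $\Theta(t')>\Theta(t)$, has infimum $m<1$. Since $u$ is nonincreasing in time, we may restrict to $t_0\le t<t'\le t_1$. Also $u(y,t')=0$, so $|x-y|\ge\delta$. As $\varphi$ vanishes at infinity, $m$ is positive and is attained at some $(x,y,t,t')$.

Lemma \ref{two} applies to $A=A_{t'}$, $U=\Om_t$ and $d=m(\Theta(t')-\Theta(t))\varphi$. We estimate the two curvatures. The point $y(\tau)=(\tau/t)^\al y$ lies outside $\Om_\tau$. Hence
$$|y(\tau)-x|-m\varphi(x)\big(\Theta(t')-\Theta(\tau)\big)$$
has a minimum at $\tau=t$, which gives $-\al y\cdot e/t=m\varphi(x)a(t)$. By Lemma \ref{basic}(2) and scaling,
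\begin{equation}\label{Hy}
H(U,y)\ge m\varphi(x)a(t).
\end{equation}
Next, $1+|z-y|-m\varphi(z)(\Theta(\tau)-\Theta(t))$ touches the subsolution $\chi_{\{u\ge\delta\}}$ from above at $(z,\tau)=(x,t')$. Since $\Theta\in C^{1,1}$, we may replace $\Theta(\tau)$ by a quadratic polynomial which touches it from below at $t'$. This yields
\begin{equation}\label{Hx}
\la H(A,x)\le m\varphi(x)a(t').
\end{equation}

We use \eqref{twoineq} with $R=1+|x-x_0|$. Note that $A\subset U$, that $U\setminus A\supset\Om_t\setminus\Om_{t'}$, and that $|\la^{-1-s}-1|\le C\ell$, where $\ell=m\varphi(x)\int_t^{t'}a$. Inserting \eqref{Hy} and \eqref{Hx} and dividing by $\varphi(x)$, we get
$$c_2\big(\mu(t')-\mu(t)\big)\le m\Big(a(t')-a(t)+C_2\int_t^{t'}a\Big),$$
with $c_2,C_2$ independent of $c_1,C_1$. Choose $C_1=C_2+1$ and $c_1\le c_2$. By \eqref{ode}, the right side is at most $c_2(\mu(t')-\mu(t))-m\int_t^{t'}a$. This contradicts $\Theta(t')>\Theta(t)$, and proves \eqref{claim}.

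Now let $x,y,t,t'$ be as in the theorem. Take $x_0=x$ and $\delta=u(x,t')$ in \eqref{claim}, and let $t_0\to0$, $t_1\to\infty$. The limit of $a(\tau)$ is at least $c_1e^{-C_1}(\mu(\tau)-\mu(\tau-1))$, which gives \eqref{Har}.
\end{proof}

\section{Regularity for self-expanders}

Throughout this section we assume $K\ne\Om$ and write $M=\partial K$. The \emph{arrival time} is defined by $T(x)=\sup\{t:x\in\Om_t\}$ for $x\in\Om$, and $T=0$ on $\Om^c$. It is positive in $\Om$ and homogeneous of degree $1+s$, and $\Om_t=\{T>t\}$ for $t\ge0$.

\subsection{Lipschitz regularity}

\begin{lemma}\label{Lip}
$T$ is finite and continuous on $\R^n$, and locally Lipschitz in $\Om$. We have $M=\{T=1\}$. Near each $p\in M$, the set $K$ is the region above a Lipschitz graph in the direction $p$.
\end{lemma}

\begin{proof}
First, $|\Om\setminus K|>0$. Otherwise $K$ is dense in $\Om$, so some point of $K$ has a nearest point $y\in K^c$ which lies in $\Om$. Then $H(K,y)=-\infty$ by \eqref{ball}, contrary to Lemma \ref{basic}(2).

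Let $R\ge1$ be so large that $|(\Om\setminus K)\cap B_R|>0$. Theorem \ref{Harnack} with $\rho=2R$ gives $c_R>0$ such that
\begin{equation}\label{sep}
\dist(x,\Om_t^c)\ge c_R(t'-t)\qquad\text{for }1\le t<t'\le2,\quad x\in\Om_{t'}\cap B_R.
\end{equation}
By scaling, $\overline{\Om_{t'}}\subset\Om_t$ whenever $0<t<t'$. In particular $0\notin\overline K$, so $T$ is finite. The sets $\{T\ge t\}=\bigcap_{0<\tau<t}\overline{\Om_\tau}$ are closed, so $T$ is continuous. By \eqref{sep}, $T$ is Lipschitz on $\{1<T<2\}\cap B_R$. Homogeneity shows that $T$ is locally Lipschitz in $\Om$, that $M=\{T=1\}$, and that $x\cdot DT=(1+s)T$ almost everywhere in $\Om$. Hence $p\cdot DT\ge\frac12$ almost everywhere near $p$, which gives the last assertion.
\end{proof}

In particular $|M|=0$, so $K$ and $\overline K$ have the same curvature. Suppose that, after a similarity, $K$ agrees near $0\in M$ with $E=\{x_n>f(x')\}$, where $f$ is Lipschitz on $\R^{n-1}$. The function $2\int(\chi_K-\chi_E)(z)k(z-x)\,dz$ is smooth near $0$. So by Lemma \ref{basic}(2) there is a smooth function $b$ such that, at the points $x\in\partial E$ near $0$,
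\begin{equation}\label{loc}
H(E,x)\ge b(x,\nu)\ \text{ at interior balls},\qquad H(E,x)\le b(x,\nu)\ \text{ at exterior balls}.
\end{equation}
For minimizers of the fractional perimeter, Lipschitz graphs are smooth by Figalli--Valdinoci \cite{FV} and Barrios--Figalli--Valdinoci \cite{BFV}. We only have \eqref{loc}, whose right side depends on $\nu$, so we give a direct proof.

\subsection{H\"older continuity of the normal}

\begin{lemma}\label{Holder}
Near each of its points, $M$ is of class $C^{1,\beta}$ for some $\beta>0$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$ be a Lipschitz constant of $f$, and put $\theta=1/(2+2\Lambda)$. In this proof constants may depend on $\Lambda$ and $b$. Fix $X=(X',f(X'))$ near $0$, and write $B'_r$ for the ball of radius $r$ about $X'$ in $\R^{n-1}$. Let $\xi\in\R^{n-1}$ be a unit vector, $|m|\le\Lambda$, and $v=m-\partial_\xi f$. We claim that if $\rho$ is small and $v\ge0$ in $B'_{6\rho}$, then
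\begin{equation}\label{WH}
\frac1{|B'_{\theta\rho}|}\int_{B'_{\theta\rho}}v\le C\Big(\operatorname*{ess\,inf}_{B'_{\theta\rho}}v+\rho^{1+s}+\rho^{1+s}\int_{|w|>6\rho}\frac{v_-(X'+w)}{|w|^{n+s}}\,dw\Big).
\end{equation}

Increasing $m$ slightly, we may assume that $v$ has a positive lower bound in $B'_{6\rho}$. For $0<h\ll\rho$ set
$$A=\overline E+h(\xi,m)=\{x_n\ge f+g_h\},\qquad g_h(x')=\int_0^hv(x'-\tau\xi)\,d\tau.$$
Then $g_h>0$ in $B'_{5\rho}$. Fix $\varphi\in C_c^\infty(B_2)$ with $0\le\varphi\le1$, $\varphi=1$ on $B_1$ and $|D\varphi|^2\le C\varphi$. Let $\ep$ be the largest number such that
$$\dist(z,E^c)\ge d(z):=\ep\,\varphi\big((z-X)/\rho\big)\qquad\text{for all }z\in A.$$
Then $0<\ep\le g_h\le Ch$ on $B'_{\theta\rho}$, and there are $x\in A$, $y\notin E$ with $|x-y|=d(x)=\ell>0$.

Lemma \ref{two} applies with $U=E$, $R=3\rho$ and $r=c\rho\sqrt{\ell/\ep}$, for a small $c$. Here $\ell r^{-1-s}\le C\ep\rho^{-1-s}$, since $s<1$. The two normals differ by at most $C\ep/\rho$, and $|\la-1|\le C\ep/\rho$. Hence \eqref{loc} gives $\la^{-s}H(A,x)-H(E,y)\le C(h+\ep/\rho)$. Now \eqref{twoineq} implies
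$$\rho^{-n-s}\int_{B'_{\theta\rho}}g_h\le C\Big(h+\ep\rho^{-1-s}+\int_{|w|>5\rho}\frac{(g_h)_-(X'+w)}{|w|^{n+s}}\,dw\Big).$$
The functions $g_h/h$ are bounded, and converge to $v$ almost everywhere along a sequence $h\to0$. This proves \eqref{WH}.

The rest is the usual iteration (compare \cite{Si}). Let $\kappa=\theta/6$ and $r_j=\kappa^jr_0$. We construct nested intervals $[m_j,m_j']$ of length $2\Lambda\kappa^{j\beta}$ which contain $\partial_\xi f$ almost everywhere in $B'_{r_j}$, starting from $[-\Lambda,\Lambda]$. Given those up to the index $j$, put $\rho=r_j/6$. One of the functions $m'_j-\partial_\xi f$ and $\partial_\xi f-m_j$ has mean at least $\Lambda\kappa^{j\beta}$ on $B'_{\theta\rho}=B'_{r_{j+1}}$. Call it $v$. The earlier steps give
$$v_-(X'+w)\le2\Lambda\kappa^{j\beta}\Big(\big(|w|/(\theta\rho)\big)^\beta-1\Big)\qquad\text{for }|w|>6\rho.$$
So the last two terms in \eqref{WH} are an arbitrarily small multiple of $\kappa^{j\beta}$, if $\beta$ and $r_0$ are small. Then $v\ge c\Lambda\kappa^{j\beta}$ in $B'_{r_{j+1}}$, with $c$ independent of $\beta$. If also $2(1-\kappa^\beta)\le c$, we obtain the next interval. The constants do not depend on $X$ or $\xi$, so $Df\in C^\beta$ near $0$.
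\end{proof}

\subsection{Smoothness}

\begin{lemma}\label{smooth}
$M$ is smooth.
\end{lemma}

\begin{proof}
Let $\gamma>0$ with $\gamma,\gamma+s\notin\mathbb Z$. We show that an open part of $M$ of class $C^{1+\gamma}$ is of class $C^{1+s+\gamma}$. The lemma follows by iteration, starting from an exponent $\beta$ in Lemma \ref{Holder} with $\beta+js\notin\mathbb Z$ for all $j\ge0$.

We write $M$ as a graph over the tangent plane at a given point, rescale and cut off. Then \eqref{loc} holds with $f$ compactly supported and as small as we like in $C^{1+\gamma}(\R^{n-1})$. In this proof $x,w\in\R^{n-1}$. Put
$$G(p)=\int_0^p(1+\tau^2)^{-\frac{n+s}2}d\tau,\qquad p_\pm=\frac{f(x\pm w)-f(x)}{|w|},\qquad a(x,w)=\int_0^1G'\big(\tau p_+-(1-\tau)p_-\big)\,d\tau,$$
and
$$\delta v(x,w)=v(x+w)+v(x-w)-2v(x),\qquad\mathcal Lv(x)=\int\frac{a(x,w)\,\delta v(x,w)}{|w|^{n+s}}\,dw.$$
At a point with an interior or exterior ball, symmetrizing \eqref{H} and integrating vertically gives
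$$H\big(E,(x,f(x))\big)=\int\frac{G(p_+)+G(p_-)}{|w|^{n-1+s}}\,dw=\mathcal Lf(x).$$

Since $p_\pm$ are averages of directional derivatives of $f$, the quantity $\sup_w\|a(\cdot,w)-1\|_{C^\gamma}$ is small. For any coefficient $\tilde a$ we have
\begin{equation}\label{bdd}
\Big\|\int\frac{\tilde a(\cdot,w)\,\delta v(\cdot,w)}{|w|^{n+s}}\,dw\Big\|_{C^\gamma}\le C_\gamma\sup_w\|\tilde a(\cdot,w)\|_{C^\gamma}\|v\|_{C^{1+s+\gamma}}.
\end{equation}
Indeed, by the Leibniz rule we may assume $\gamma<1$. Let $\|v\|_{C^{1+s+\gamma}}=1$ and $q=\min\{2,1+s+\gamma\}$. Then $|\delta v(x,w)|\le C\min\{1,|w|^q\}$. Moreover $|\delta v(x+h,w)-\delta v(x,w)|$ is at most $C|h||w|^{s+\gamma}$ for $|w|\ge|h|$, and at most $C|w|^q|h|^{1+s+\gamma-q}$ for $|w|\le|h|$. Integration gives \eqref{bdd}.

For $a\equiv1$ the operator is $-c(-\Delta)^{(1+s)/2}$, and $1+c(-\Delta)^{(1+s)/2}$ is an isomorphism from $C^{1+s+\gamma}(\R^{n-1})$ to $C^\gamma(\R^{n-1})$ (see for instance \cite{DK}). By \eqref{bdd}, so is $1-\mathcal L$.

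Let $\eta\ge0$ be a smooth cutoff which equals $1$ near $0$ and is supported where \eqref{loc} holds. We have
$$\delta(\eta f)=\eta\,\delta f+f\,\delta\eta+\sum_\pm\big(\eta(x\pm w)-\eta(x)\big)\big(f(x\pm w)-f(x)\big).$$
The last two terms have $C^\gamma$ norm at most $C\min\{1,|w|^2\}$ in $x$. Also $b$, evaluated along the graph, is of class $C^\gamma$. Thus there is $g\in C^\gamma(\R^{n-1})$ such that $(1-\mathcal L)(\eta f)\le g$ wherever a smooth function touches $\eta f$ from above, and the opposite inequality holds wherever one touches from below.

Solve $(1-\mathcal L)v=g$ in $C^{1+s+\gamma}$, and let $v_j$ be mollifications of $v$. Then $(1-\mathcal L)v_j\to g$ uniformly. Put $\omega=(1+|x|^2)^{1/2}$, so that $\mathcal L\omega$ is bounded. At a maximum point of $\eta f-v_j-\ep\omega$ we get $\eta f-v_j\le o(1)+C\ep$ as $j\to\infty$. Hence $\eta f\le v$. The reverse inequality follows in the same way. So $f\in C^{1+s+\gamma}$ near $0$.
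\end{proof}

\begin{theorem}\label{reg}
If $K\neq\Om$, then all the conclusions of Theorem \ref{main}(2) hold. The function $T$ is smooth in $\Om$ with $DT\ne0$, and $V=1/|DT|$ satisfies $V(x)=H(\Om_{T(x)},x)$. For all $x\in\Om$ and $\rho>0$,
\begin{equation}\label{speed}
V(x)\ge c\rho^{-n-s}\big|\{z\in\Om\cap B_\rho(x):\ T(x)-\rho^{1+s}<T(z)<T(x)\}\big|.
\end{equation}
\end{theorem}

\begin{proof}
By Lemmas \ref{Lip} and \ref{smooth}, $M=\{T=1\}$ is a closed subset of $\R^n$ and a smooth hypersurface, with $x\cdot\nu>0$. It satisfies \eqref{SE} by Lemma \ref{basic}(2). By homogeneity, each ray in $\Om$ meets $M$ exactly once, and $T$ is smooth in $\Om$. On $M$ we have $x\cdot DT=1+s$, so $V=\al x\cdot\nu=H(K,x)$. This identity extends to $\Om$ by scaling. Finally, apply \eqref{Har} with $y=x-\ep DT(x)$, $t=T(y)$ and $t'\uparrow T(x)$. Letting $\ep\to0$ gives \eqref{speed}.
\end{proof}

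\section{Existence and nonexistence for self-expanders}

It remains to decide when $K=\Om$. In both directions we use the calibration of a foliation for the fractional perimeter, due to Cabr\'e \cite{Ca} and Pagliari \cite{Pa}.

\subsection{Barriers in cones which are not minimizing}

\begin{theorem}\label{move}
If $\Om$ is not inward minimizing, then $K\ne\Om$.
\end{theorem}

\begin{proof}
By scaling, \eqref{inmin} fails for some subset of $Q=\Om\cap B_1$. For $\eta>0$ and measurable $F\subset Q$ let
$$J(F)=L(F,\Om\setminus F)+L(Q\setminus F,\Om^c)+\eta|F|.$$
Then $J(Q)<\infty$. The first term controls $\chi_F$ in $W^{s,1}$ on each ball contained in $\Om$. So $J$ has a minimizer $F$, by compactness and Fatou's lemma. For small $\eta$ we have $\inf J<J(\emptyset)$, whether or not $J(\emptyset)$ is finite. Fix such an $\eta$, so that $|F|>0$. With $E=\Om\setminus F$, the inequality $J(F\setminus S)\ge J(F)$ reads
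\begin{equation}\label{EL}
L(S,E^c\setminus S)-L(S,E)\ge\eta|S|\qquad\text{for }S\subset F,
\end{equation}
where $L(S,E)<\infty$.

Let $Z\subset\overline{B_1}$ be the support of the measure $\chi_F\,dx$. We may assume $F\subset Z$. The open set $W=\Om\setminus Z$ is contained in $E$, and $W\ne\Om$. Suppose that $W$ has an interior ball $B$ at $x\in\partial W$. If $x\in\partial\Om$, then $H(W,x)\ge H(\Om,x)\ge0=x\cdot\nu$. Otherwise $x\in Z\cap\Om$, and we claim that $H(E,x)\ge\eta$.

We argue as in \cite{Ca}. Let $B_r(q)$ be a smaller ball inside $B$, tangent to it at $x$. For small $\tau>0$ we have $B_{r+\tau}(q)\subset\Om$. The set $S=F\cap B_{r+\tau}(q)$ has positive measure, and it shrinks to $x$ as $\tau\to0$. For $z\in S$ put $B^z=B_{|z-q|}(q)$. A point $z'\in S$ lies in $B^z$ exactly when $|z'-q|<|z-q|$. So the interactions within $S$ cancel, and
$$\int_SH_\ep(E\cup B^z,z)\,dz=L_\ep(S,E^c\setminus S)-L_\ep(S,E),$$
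where $L_\ep$ is defined with the truncated kernel. Fix $\delta>0$ and let $\ep\to0$. By \eqref{EL}, for small $\tau$,
$$\eta\le\sup_{z\in S}\Big(H(B^z,z)-2\int_{E\setminus(B^z\cup B_\delta(x))}k(z'-z)\,dz'\Big).$$
Letting $\tau\to0$ and then $\delta\to0$, we get the claim from \eqref{ball}.

Let $\la=\eta^\al$. At the points of $\partial(\la W)\cap\Om$ with an interior ball, the claim gives
$$H(\la W,x)\ge\eta\la^{-s}=\la\ge|x|\ge\al x\cdot\nu.$$
Hence $K\subset\la W\ne\Om$ by Lemma \ref{basic}(3).
\end{proof}

\subsection{Nonexistence in minimizing cones}

\begin{lemma}\label{calib}
Suppose that $\Om$ is inward minimizing and $K\ne\Om$. Let $\zeta:\Om\to[0,1]$ be locally Lipschitz and vanish outside a bounded set. Then
\begin{equation}\label{cal}
\int_\Om V\zeta\le2\iint_{\{x,z\in\Om,\ T(z)<T(x)\}}\big(\zeta(x)-\zeta(z)\big)_+\,k(x-z)\,dz\,dx.
\end{equation}
\end{lemma}

\begin{proof}
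For $x\in\Om$ let $d(x)=\dist(x,\Om^c)$ and $m(x)=\int_{\Om^c}k(x-z)\,dz$. We first show that $m\ge cd^{-s}$. Let $y\in\partial\Om$ be nearest to $x$, and write $d=d(x)$. Mean convexity and \eqref{ball} give $\int_{\Om\setminus B_d(x)}k(z-y)\,dz\le Cd^{-s}$. For $S=B_{\theta d}(y)\setminus B_d(x)$ this implies
$$|S\cap\Om|\le C\theta^s(\theta d)^n\le|S|/2,$$
if $\theta=\theta(n,s)$ is small. Thus $|\Om^c\cap B_{2d}(x)|\ge cd^n$, and the bound follows. By \eqref{finite}, $m$ and $d^{-s}$ are integrable on bounded subsets of $\Om$.

Let $\psi_\ep=\min\{1,(d/\ep-1)_+\}$. For every $R$ we have
\begin{equation}\label{cut}
\int_{\Om\cap B_R}\int_\Om|\psi_\ep(x)-\psi_\ep(z)|\,k(x-z)\,dz\,dx\to0\qquad\text{as }\ep\to0.
\end{equation}
Indeed, the part with $z\in B_{2R}$ is at most $C\ep^{-s}|\{d<2\ep\}\cap\Om\cap B_{2R}|$, which tends to zero since $d^{-s}$ is integrable. The other part tends to zero by dominated convergence.

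Put $\sigma(x,z)=\operatorname{sign}(T(x)-T(z))$. Then $V(x)$ is the principal value of $\int\sigma(x,z)k(x-z)\,dz$. The convergence is uniform on compact subsets of $\Om$, where the level sets of $T$ are uniformly smooth. For a function $\xi$ write $[\xi]=\xi(x)-\xi(z)$ and $\bar\xi=\frac12(\xi(x)+\xi(z))$. If $\xi$ is Lipschitz with compact support in $\Om$, the antisymmetry of $\sigma$ gives
$$\int_\Om V\xi=\int_\Om m\xi+\frac12\iint_{\Om\times\Om}\sigma[\xi]\,k.$$
Take $\xi=\zeta\psi_\ep$. We have $[\xi]=[\zeta]\bar\psi_\ep+\bar\zeta[\psi_\ep]$, and $\sigma[\zeta]=2(\sigma[\zeta])_+-|[\zeta]|$ almost everywhere. By \eqref{cut} and monotone convergence,
$$\int_\Om V\zeta+\frac12\iint_{\Om\times\Om}|[\zeta]|\,k\le\int_\Om m\zeta+\iint_{\Om\times\Om}(\sigma[\zeta])_+\,k.$$
Apply \eqref{inmin} to $\{\zeta>\tau\}$ and integrate over $\tau\in(0,1)$. This gives $\int m\zeta\le\frac12\iint|[\zeta]|\,k$. Since $\int m\zeta$ is finite, \eqref{cal} follows.
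\end{proof}

\begin{theorem}\label{static}
If $\Om$ is inward minimizing, then $K=\Om$.
\end{theorem}

\begin{proof}
Suppose $K\neq\Om$. Let $Y=\{0<T<3\}$ and
$$\mathcal D(R)=\int_{Y\cap B_R}V,\qquad R\ge1.$$
This function is positive and nondecreasing. Lemma \ref{calib} with $\zeta=\min\{1,(2-|x|/R)_+\}$ gives $\mathcal D(R)\le CR^{n-s}$. We will show that for every $\beta\le n$,
\begin{equation}\label{improve}
\mathcal D(R)=O(R^\beta)\quad\Longrightarrow\quad\mathcal D(R)=O(R^{\beta-s}).
\end{equation}
After finitely many steps the exponent is negative, which is a contradiction.

Let $S\subset\Om$ be measurable, with diameter at most $\rho$ and $\operatorname{osc}_ST\le\rho^{1+s}$. Half of $S\times S$, in measure, satisfies $T(z)<T(x)$. So integrating \eqref{speed} over $S$ gives $|S|^2\le C\rho^{n+s}\int_SV$. We deduce that
\begin{equation}\label{box}
|S|^2\le C\rho^n\int_SV\qquad\text{if }S\subset Y\text{ lies in a cube of side }\rho\text{ and }\operatorname{osc}_ST\le\rho.
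\end{equation}
For $\rho\le1$, split $S$ into at most $2\rho^{-s}$ parts on which $\operatorname{osc}T\le\rho^{1+s}$. For $\rho\ge1$, split $S$ into at most $C\rho^n$ parts contained in unit cubes, and use $T<3$. In both cases \eqref{box} follows from the Cauchy--Schwarz inequality. In particular,
\begin{equation}\label{vol}
|Y\cap B_R|^2\le CR^n\,\mathcal D(R).
\end{equation}

Now take $\zeta=\min\{1,(3-T-|x|/R)_+\}$ in Lemma \ref{calib}. Since $\zeta=1$ on $\{0<T<1\}\cap B_R$ and $V$ is homogeneous of degree $-s$, the left side of \eqref{cal} is at least $c\,\mathcal D(R)$. If a pair $(x,z)$ contributes to the right side, then $x\in Y\cap B_{3R}$, $z\in Y$, and
$$0<T(x)-T(z)<\frac{|x-z|}R,\qquad\zeta(x)-\zeta(z)\le\min\Big\{1,\frac{|x-z|}R\Big\}.$$
We group these pairs according to $\rho/2<|x-z|\le\rho$, where $\rho=2^jR$ and $j\in\mathbb Z$.

Let $j\le0$. Then $x,z\in B_{4R}$, and the points $(x,T(x))$ and $(z,T(z))$ lie in equal or adjacent cubes of the grid of side $\rho$ in $\R^{n+1}$. By \eqref{box}, the set of these pairs has measure at most $C\rho^n\mathcal D(4R)$. Their total contribution is at most
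$$C\sum_{j\le0}\frac\rho R\,\rho^{-n-s}\rho^n\,\mathcal D(4R)\le CR^{-s}\mathcal D(4R)=O(R^{\beta-s}).$$

Let $j\ge1$. Then $z\in B_{4\rho}$. By \eqref{vol}, the total contribution of these pairs is at most
$$C\sum_{j\ge1}\rho^{-n-s}\,|Y\cap B_{3R}|\,|Y\cap B_{4\rho}|=O\Big(R^{\beta-s}\sum_{j\ge1}2^{j(\frac{\beta-n}2-s)}\Big)=O(R^{\beta-s}).$$
This proves \eqref{improve}.
\end{proof}

\subsection{Fattening and smoothing of cones}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Theorem \ref{static} and Lemma \ref{basic}(1). Part (2) follows from Theorems \ref{move} and \ref{reg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fat}]
Since $|\partial\Om|=0$, the cone $\Om$ is minimizing exactly when both $\Om$ and $\Om^-$ are inward minimizing. In that case neither of them moves, and the set \eqref{front} equals $\partial\Om$. Otherwise Theorem \ref{main}(2) applies to one of them, say $\Om$. Since $\Om^-_t\subset\Om^-$, the set \eqref{front} then contains the nonempty open set $\{0<T<t\}$.
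\end{proof}

\begin{proof}[Proof of Corollary \ref{Lawson}]
The set $\Sigma=\Sp\setminus\Om$ is nonempty, because $\R^n\setminus\{0\}$ is not mean convex. Let $\Om'$ be the cone over the points of $\Sp$ at spherical distance greater than $\ep$ from $\Sigma$. For small $\ep$ it is nonempty and contains $Z$. Also $|\partial\Om'|=0$, since positive level sets of a distance function are null.

Let $x\in\partial\Om'\cap\Sp$, and choose $y\in\Sigma$ at distance $\ep$ from $x$. The cones over the caps of radius $\ep$ about $x$ and $y$ show that $\Om$ has an interior ball at $y$, and that $\Om'$ has an exterior ball at $x$ with $x\cdot\nu=0$. Let $O$ be the rotation in the plane of $x$ and $y$ with $Ox=y$. It moves each point of $\Sp$ by at most $\ep$, so $O\Om'\subset\Om$. The difference has positive measure, since $\Om\setminus\Om'$ does. Therefore
$$H(\Om',x)=H(O\Om',y)>H(\Om,y)\ge0.$$
If $\Om'$ has an interior ball at the origin, then $H(\Om',0)\ge H(\Om,0)\ge0$. Hence $\Om'$ is mean convex. By Lemma \ref{basic}(2), the strict inequality above shows that $\Om'_1\ne\Om'$. So Theorem \ref{reg} applies to $\Om'$, and we take $U=\Om'_t$ with $t$ so small that $Z\subset\Om'_t$.
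\end{proof}

\end{document}
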